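\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}{Problem}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\Qb{\overline{\mathbb Q}}
\def\ee{\varepsilon}
\def\zz{{\bf z}}\def\xx{{\bf x}}\def\rr{{\bf r}}\def\mm{{\bf m}}
\def\sv{{\bf s}}\def\ev{{\bf e}}
\def\sing{\mathcal V}\def\D{\mathcal D}
\def\HF{\mathsf F}\def\HW{\mathsf W}
\def\gr{\operatorname{gr}}

\begin{document}

\begin{center}
{\LARGE\bf Asymptotics of multivariate sequences:\\[1mm]
the connection problem in three and four variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
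We solve the connection problem for rational generating functions in three
variables. An algorithm takes any such function with algebraic coefficients,
and any rational ray of indices, and returns the dominant asymptotics along
that ray, with leading constants certified to be nonzero. Nothing is assumed
about singularities, minimal points or critical points at infinity. In four
variables, where the lacunas of Baryshnikov, Melczer and Pemantle first
appear, we compute the exact exponential growth rate for $1/Q^k$, for every
polynomial $Q$, in all rational directions outside a computable hypersurface.
Both algorithms terminate unconditionally. The proofs show that every
cancellation which must be certified is a linear relation between integrals
on algebraic curves, and is therefore governed by a theorem of Huber and
W\"ustholz.

\section{Introduction}

Let $P$ and $Q$ be Laurent polynomials in $d$ variables with algebraic
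coefficients, and let $k\ge1$ be an integer. Fix a torus with rational radii
on which $Q$ does not vanish, and let
\begin{equation}\label{eq:F}
F(\zz)=\frac{P(\zz)}{Q(\zz)^k}=\sum_{\mm\in\Z^d}a_\mm\zz^\mm
\end{equation}
be the expansion converging there. Power series correspond to small radii.
Write $\sing$ for the zero set of $Q$ in $(\C^*)^d$. A basic aim of analytic
combinatorics in several variables (ACSV) is an algorithm that reads $F$ and
returns the asymptotics of its coefficients \cite{PWM}.

Along a ray, the sequence $a_{n\rr+\sv}$ is P-recursive, and its recurrence
supplies a finite list of possible behaviors $\rho^{-n}n^\beta(\log n)^e$.
Finding which of them occur is the {\em connection problem}. Their
coefficients can be approximated to any precision \cite{Mez}, so a nonzero
coefficient is eventually recognized. Approximation cannot show that a
coefficient is zero, and until that is settled even the exponential rate is
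unknown. See \cite[Section~7.2]{MW} for this obstacle in lattice path
enumeration.

For $d=2$ the generating function along a ray is algebraic and the problem is
classical \cite[Section~VII.7]{FS}; a geometric algorithm for smooth $\sing$
is given in \cite{DHP}. For $d\ge3$ the methods of ACSV come with
hypotheses. The algorithms of Melczer and Salvy \cite{MS} require $\sing$ to
be smooth and to have nondegenerate minimal critical points. Formulae are
available at multiple points and at quadratic cone points \cite{PWM,BP}, and
Morse theory applies when there are no critical points at infinity
\cite{BMP22}. Baryshnikov, Melczer and Pemantle \cite{BMP} proved that the
point expected to dominate may contribute nothing: at a minimal quadratic
cone point, with $d$ even and $d>2k$, the exponential rate drops on an open
cone of directions. They call this a lacuna, after \cite{ABG}. They ask for
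an algorithm to locate the highest critical points at which the Cauchy torus
has a nonzero relative homology class.

Even that algorithm would not settle the connection problem, because a
nonzero class may have zero integral for arithmetic reasons.
Example~\ref{eg:landen} shows this already for $d=3$. It is known that
connection constants are values of $G$-functions \cite{FR}, and that some
questions about P-recursive sequences reduce to testing integrals for zero
\cite{Ken}. For general periods, finding such a test is a problem posed by
Kontsevich and Zagier \cite{KZ}. For integrals on curves it was solved by
Sert\"oz, Ouaknine and Worrell \cite{SOW}, building on Huber and W\"ustholz
\cite{HW}.

The purpose of this paper is to show that integrals on curves suffice for the
whole connection problem in three variables. They also suffice for the
exponential rate of $1/Q^k$ in four variables, although there the relevant
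integrals live on surfaces. To our knowledge these are the first such
algorithms for $d\ge3$ that allow an arbitrary variety $\sing$.

\section{Main results and outline}

\subsection*{Main results}

Throughout, {\em semialgebraic} means semialgebraic over the real algebraic
numbers, with $\C$ identified with $\R^2$.

\begin{defn}[$1$-period]\label{def:period}
A {\bf $1$-period} is a finite sum of integrals $\int_a^b\varphi(w)\,dw$,
where $a<b$ are real algebraic and $\varphi$ is a complex-valued
semialgebraic function, analytic on $[a,b]$. To compute a $1$-period means to
produce such a sum.
\end{defn}

These are the integrals of rational differentials on curves over $\Qb$ along
chains with algebraic endpoints. They form a $\Qb$-vector space containing
$1$ and $\pi$.

\begin{thm}[three variables]\label{th:ray}
There is an algorithm which, given any expansion \eqref{eq:F} with $d\le3$
and any $\rr,\sv\in\Z^d$ with $\rr\ne0$, decides whether $a_{n\rr+\sv}=0$ for
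all large $n$. If not, it computes $\beta\in\Q$, $e\in\{0,1\}$, distinct
algebraic numbers $\rho_1,\dots,\rho_J$ of a common modulus $R>0$, and
nonzero $1$-periods $p_1,\dots,p_J$, with $J\ge1$, such that
\begin{equation}\label{eq:ray}
a_{n\rr+\sv}=\frac{n^\beta(\log n)^e}{\pi\,\Gamma(\beta_0)}
\Bigl(\sum_{j=1}^Jp_j\,\rho_j^{-n}+o(R^{-n})\Bigr).
\end{equation}
Here $\beta_0\in(0,1]$ is congruent to $\beta$ modulo $1$.
\end{thm}

A single ray need not represent its neighbors. The exponential rate used in
ACSV is therefore
\[
\Lambda_F(\rr):=\lim_{\ee\downarrow0}\ \limsup_{n\to\infty}\
\max_{|\mm-n\rr|\le\ee n}|a_\mm|^{1/n},
\]
where $|\cdot|$ denotes the $\ell^1$ norm on indices.

\begin{thm}[four variables]\label{th:cone}
Suppose that either
\begin{enumerate}[(i)]
\item $d\le3$; or
\item $d\le\max\{4,\,2k+1\}$, and $\sing$ has an algebraic Whitney
stratification with connected strata, on none of which $P$ vanishes
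identically. For example, $P=1$ and $Q$ is arbitrary.
\end{enumerate}
Then one can compute a nonzero homogeneous polynomial $D_0$ with the
following property. For every primitive $\rr\in\Z^d$ with $D_0(\rr)\ne0$, the
rate $\Lambda_F(\rr)$ is an algebraic number, and an algorithm computes it
exactly from $F$ and $\rr$.
\end{thm}

Cauchy's inequality bounds $\Lambda_F(\rr)$ by the infimum of $|\zz^{-\rr}|$
over the domain of convergence, a number computable by quantifier
elimination. Theorem~\ref{th:cone} thus decides whether the rate drops below
this bound, and by how much.

It is remarked in \cite{BMP} that the constants in such asymptotic formulae
lack a good characterization. For limits in three variables there is an exact
one. It also shows that any algorithm as in Theorem~\ref{th:ray} contains a
zero test for all $1$-periods.

\begin{thm}\label{th:const}
The limits of the convergent sequences $(a_{n\rr+\sv})_{n\ge0}$ with $d=3$
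are exactly the numbers $p/\pi$, where $p$ is a $1$-period. Given $p$, such a
sequence can be constructed.
\end{thm}

\subsection*{Motivation}

\begin{example}[an arithmetic lacuna]\label{eg:landen}
Let $H=x+x^{-1}+y+y^{-1}$ and $0<\lambda<1/5$. Expand
\[
F_\lambda=\frac1{1-t}\left(\frac4{1-tH/5}-\frac5{1-\lambda tH}\right)
\]
in powers of $t$. The coefficients of $x^0y^0t^n$ have generating function
\[
\frac2\pi\cdot\frac{4{\bf K}(4t/5)-5{\bf K}(4\lambda t)}{1-t},
\]
where ${\bf K}$ is the complete elliptic integral as a function of its
modulus. Landen's identity
${\bf K}(2\sqrt\kappa/(1+\kappa))=(1+\kappa){\bf K}(\kappa)$ gives
$4{\bf K}(4/5)=5{\bf K}(1/4)$. Since ${\bf K}$ is increasing on $(0,1)$, the
exponential rate on this ray is $1$ for $\lambda\ne1/16$ and $4/5$ for
$\lambda=1/16$. No new singularity of $\sing$ appears at $\lambda=1/16$: its
components are smooth and meet transversely throughout. The drop is caused by
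an isogeny between two elliptic curves.
\end{example}

\subsection*{Heuristic argument}

The generating function of a ray is an integral over $d-1$ circles. One
integration is a residue, so what remains is an integral over a cycle in a
family of varieties of dimension $d-2$. When $d=3$ these are curves. As a
curve degenerates, the cycle breaks into arcs on the components of the limit,
joined by thin necks. The arcs should give $1$-periods and the necks
logarithms.

When $d=4$ we meet surfaces. However, a drop on an open cone of directions
persists when $F$ is multiplied by a monomial. For $F=1/Q$, a certain cycle
must then annihilate a whole family of forms, including all holomorphic
$2$-forms. By the Lefschetz theorem on $(1,1)$-classes the cycle is
algebraic, and its periods again come from curves. At a quadratic cone point
one should picture the difference of the two rulings of a quadric surface.

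\subsection*{Outline of actual proof}

\begin{enumerate}[1.]
\item Reduce to a finite test at each of finitely many points
(Section~\ref{sec:prelim}).
\item Expand an arbitrary one-dimensional semialgebraic integral in its
parameter, with computable $1$-periods as coefficients
(Section~\ref{sec:expand}). Theorem~\ref{th:ray} follows in
Section~\ref{sec:ray}.
\item Show, in any dimension, that finitely many parallel rays control a cone
of directions (Section~\ref{sec:cone}).
\item Show that a drop forces two homology classes to be Hodge classes
(Section~\ref{sec:hodge}). The drop then has a finite certificate, which
proves Theorem~\ref{th:cone} in Section~\ref{sec:proof}.
\end{enumerate}
Theorem~\ref{th:const} is proved in Section~\ref{sec:const}.

\section{Preliminaries: rays, semialgebraic sets, periods}\label{sec:prelim}

\subsection*{Rays}

We may assume $d\ge3$ by adding unused variables. Let $\rr$ be primitive.
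Choose monomial coordinates $(\xx,t)=(x_1,\dots,x_{d-1},t)$ with $t=\zz^\rr$.
Rescale so that the given torus is the unit torus; this multiplies $a_\mm$ by
a known exponential factor. Near $|t|=1$,
\begin{equation}\label{eq:f}
f_\sv(t):=\sum_{n\in\Z}a_{n\rr+\sv}t^n
=\frac1{(2\pi i)^{d-1}}\int_{|x_1|=\dots=|x_{d-1}|=1}\zz^{-\sv}F\,\frac{d\xx}{\xx}.
\end{equation}
In Theorem~\ref{th:ray}, $\rr$ may be $g$ times a primitive vector. In that
case we average $\zz^{-\sv}F$ over $t\mapsto\zeta t$ with $\zeta^g=1$, and
take $t^g$ as the new variable. This returns us to the primitive case.

Creative telescoping computes a nonzero operator
$L\in\Qb[t]\langle\partial_t\rangle$ annihilating $f=f_\sv$ \cite{BLS}. By
the regularity theorem \cite{Del}, every branch of $f$ has at most polynomial
growth in sectors at every point, including $\infty$. Let $\Sigma\subset\Qb$
be a finite set containing $0$ and the singular points of $L$. We are free to
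enlarge it.

Let $R(f)$ be the supremum of those $R$ for which $f$ extends holomorphically
to $1\le|t|<R$. Thus $1/R(f)=\limsup|a_{n\rr+\sv}|^{1/n}$. If $R(f)$ is
finite, it is the modulus of a point of $\Sigma$. If it is infinite,
polynomial growth gives $a_{n\rr+\sv}=0$ for large $n$.

When $1<|\rho|\le R(f)$, call $\rho$ {\bf removable} if $f$ extends
holomorphically from the annulus $1\le|t|<|\rho|$ to a neighborhood of
$\rho$. Both algorithms visit the circles $|t|=R>1$ that meet $\Sigma$, in
increasing order, and stop at the first one carrying a point which is not
removable.

Put $\tau=1-t/\rho$ and consider a convergent series
\begin{equation}\label{eq:series}
\sum_{j\ge j_0}(c_j+c_j'\log\tau)\,\tau^{j/N}.
\end{equation}
Call its $j$th term {\bf singular} if $c_j'\ne0$, or if $c_j\ne0$ and $j/N$
is not a nonnegative integer.

\begin{lem}[finite test]\label{lem:finite}
From $L$ and $\rho$ one can compute an integer $K$ such that, if a solution
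\eqref{eq:series} of $L$ has a singular term, then the least exponent
$\alpha$ of a singular term satisfies $|\alpha|\le K$.
\end{lem}

\begin{proof}
Multiply $L$ by a power of $\tau$ so that
$L=\sum_{i\ge0}\tau^iq_i(\tau\partial_\tau)$ with $q_0\ne0$. The terms
preceding the first singular term $(c+c'\log\tau)\tau^\alpha$ form a
polynomial, which $L$ maps to a polynomial. If $c'\ne0$, the coefficient of
$\tau^\alpha\log\tau$ in the image of the series is $q_0(\alpha)c'$. If
$c'=0$, the coefficient of $\tau^\alpha$ is $q_0(\alpha)c$. In either case
$q_0(\alpha)=0$.
\end{proof}

\subsection*{Semialgebraic sets}

We use quantifier elimination, cylindrical decomposition, effective
triangulation and Hardt's triviality theorem, all over the real algebraic
numbers \cite{BPR}. Derivatives and pointwise limits of semialgebraic
functions are first-order definable, hence computable. Moreover, if a
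semialgebraic function or a polynomial with a given first-order property is
known to exist, it can be found by listing all candidates and testing each.
We call this {\em exhaustion}.

\subsection*{Periods}

\begin{thm}[Sert\"oz, Ouaknine and Worrell \cite{SOW}]\label{th:SOW}
There is an algorithm that computes the $\Qb$-linear relations among finitely
many given $1$-periods. In particular, it decides whether a $1$-period is
zero.
\end{thm}

The input in \cite{SOW} consists of curves, differentials and chains. For an
integral as in Definition~\ref{def:period}, these are the normalization of
the plane curve containing the graph of $\varphi$, the form $\varphi\,dw$,
and the lift of the graph.

In four variables we use the underlying theorem directly. To a pair $(X,Y)$
of varieties over $\Qb$ and classes $\omega\in H^i_{\rm dR}(X,Y)$ and
$\gamma\in H_i(X,Y;\Q)$, attach a symbol representing $\int_\gamma\omega$.
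The algebra of {\bf formal periods} is generated by these symbols, subject to
bilinearity, functoriality and the relations given by connecting maps, with
the symbol of $2\pi i$ inverted. Symbols can be attached to all Nori motives,
and they are functorial for morphisms of such motives
\cite[Chapter~13]{HMS}.

A formally zero period is zero. Formal vanishing is also semidecidable, as
underlies the discussion in \cite{KZ}. Indeed, the groups and maps in the
relations can be computed, by triangulation on the Betti side and by
resolution of singularities and \v Cech complexes on the de Rham side. One
can therefore list all consequences of the relations.

Let $\mathcal M_1$ be the smallest full subcategory of effective Nori motives
over $\Qb$ that contains all $H^i(X,Y)$ with $i\le1$ and is closed under
subquotients and extensions. Ayoub and Barbieri-Viale \cite{ABV} identify it
with the category of $1$-motives up to isogeny, and its objects are
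subquotients of sums of the $H^1$ of pairs of dimension one. By Poincar\'e
duality on curves, $\mathcal M_1$ is stable under $M\mapsto M^\vee(-1)$.

\begin{thm}[Huber and W\"ustholz {\cite[Chapters~9 and~13]{HW}}]\label{th:HW}
A period of an object of $\mathcal M_1$ that vanishes is formally zero.
\end{thm}

\section{Expanding a one-dimensional integral}\label{sec:expand}

Expansions of parametric integrals in powers and logarithms are classical;
see for instance \cite{CLR}. What we need is the nature of the coefficients
and a way to compute them.

\begin{pr}\label{pr:expand}
Let $g:(0,1)^2\to\C$ be semialgebraic, with $g(\cdot,\tau)$ integrable for
each $\tau$. For small $\tau>0$, the integral $\int_0^1g(u,\tau)\,du$ is the
sum of a convergent series \eqref{eq:series}, in which each $c_j$ is a
$1$-period and each $c_j'$ is algebraic. The integers $N$ and $j_0$, and any
given coefficient, can be computed.
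\end{pr}

We first treat a single neck. Let
$\mathsf X=([0,1]\times\{0\})\cup(\{0\}\times[0,1])\subset\C^2$. If $\varphi$
is analytic on $[0,1]$, with Taylor coefficients $\varphi_i$ at $0$, put
\[
\langle\varphi\rangle_j:=\int_0^1\Bigl(\varphi(\xi)-\sum_{i\le j}\varphi_i\xi^i\Bigr)
\frac{d\xi}{\xi^{j+1}}+\sum_{i<j}\frac{\varphi_i}{i-j}.
\]
The integrand is analytic on $[0,1]$. Hence $\langle\varphi\rangle_j$ is a
computable $1$-period when $\varphi$ is semialgebraic.

\begin{lem}\label{lem:neck}
Let $h$ be holomorphic near $\mathsf X$, with Taylor series
$\sum h_{ij}\xi^i\eta^j$ at the origin. Let $A_j(\xi)=[\eta^j]h$ and
$B_j(\eta)=[\xi^j]h$. For small $\sigma>0$ there is a convergent expansion
\begin{equation}\label{eq:neck}
\int_\sigma^1h(\xi,\sigma/\xi)\,\frac{d\xi}\xi
=\sum_{j\ge0}\bigl(\langle A_j\rangle_j+\langle B_j\rangle_j-h_{jj}\log\sigma\bigr)\sigma^j.
\end{equation}
\end{lem}

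\begin{proof}
Choose $\ee\in(0,1)$ such that the Taylor series converges absolutely for
$|\xi|,|\eta|\le\ee$. Take $\sigma<\ee^2$ and split the integral at
$\sigma/\ee$ and $\ee$. Termwise integration of the middle part gives
\[
\sum_{i\ne j}h_{ij}\frac{\sigma^j\ee^{i-j}-\sigma^i\ee^{j-i}}{i-j}
+\sum_jh_{jj}\sigma^j(2\log\ee-\log\sigma).
\]
For small $\sigma$ the part over $[\ee,1]$ equals
$\sum_j\sigma^j\int_\ee^1A_j(\xi)\xi^{-j-1}d\xi$. The substitution
$\eta=\sigma/\xi$ turns the remaining part into the same expression with
$B_j$ in place of $A_j$. Now collect powers of $\sigma$, using
\[
\langle\varphi\rangle_j=\sum_{i\ne j}\frac{\varphi_i\,\ee^{i-j}}{i-j}
+\varphi_j\log\ee+\int_\ee^1\varphi(\xi)\frac{d\xi}{\xi^{j+1}}
\qquad(\varphi=A_j,\,B_j).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:expand}]
{\em Step 1: separating the branch points from the interval.}
For small $\tau$, a cylindrical decomposition cuts the square into bands,
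bounded by graphs of semialgebraic functions of $\tau$, on which $g$ is real
analytic. Fix a band. There $g$ is a root of an irreducible polynomial
$\Phi(u,\tau,Y)$ over $\Qb$, of some degree $\nu\ge1$ in $Y$. Let
$\Delta(u,\tau)\not\equiv0$ be the product of its leading coefficient and its
discriminant. The complex roots $u_i(\tau)$ of $\Delta$ are semialgebraic and
continuous for small $\tau$.

Cut the band along the graphs of the functions $\Re u_i$, and bisect each
resulting band. Each half is parametrized by $u=a(\tau)+\ell(\tau)w$ with
$0<w<1$, where $a$ and $a+2\ell$ are the edges before bisection. Thus
\begin{equation}\label{eq:sep}
w_i:=(u_i-a)/\ell\quad\text{satisfies}\quad\Re w_i\notin(0,2).
\end{equation}
By the Newton--Puiseux algorithm we may put $\tau=\kappa^{N_0}$ so that $a$,
$\ell$ and the $u_i$ are convergent Laurent series in $\kappa$ with
computable algebraic coefficients. The half-band contributes
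$\pm\ell\int_0^1G(w,\kappa)\,dw$, where $G$ is $g$ in the new coordinates. It
suffices to expand this last integral.

Each $w_i$ is either identically zero or equal to $\kappa^{e_i}v_i(\kappa)$,
with $e_i\in\Z$ and $v_i(0)\ne0$. By \eqref{eq:sep},
\begin{equation}\label{eq:lead}
v_i(0)\notin(0,1]\ \text{ if }e_i=0,\qquad
v_i(0)\notin(0,\infty)\ \text{ if }e_i>0.
\end{equation}

{\em Step 2: making the discriminant monomial.}
Let $E\ge0$ be an integer at least as large as every $e_i$. Split $(0,1]$
into $(0,\kappa^E]$ and the intervals $[\kappa^{e+1},\kappa^e]$ for
$0\le e<E$.

On $[\kappa^{e+1},\kappa^e]$ introduce $\xi,\eta\in(0,1]$ by $w=\kappa^e\xi$
and $\kappa=\xi\eta$. Then
\[
w-w_i=\begin{cases}
\kappa^{e_i}\,\bigl(\kappa^{e-e_i}\xi-v_i(\kappa)\bigr)&\text{if }e_i\le e,\\
\kappa^e\xi\,\bigl(1-\kappa^{e_i-e-1}\eta\,v_i(\kappa)\bigr)&\text{if }e_i>e.
\end{cases}
\]
By \eqref{eq:lead}, the factors in parentheses do not vanish on $\mathsf X$.
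If $w_i\equiv0$, then $w-w_i$ is itself a monomial. Hence, near $\mathsf X$,
the function $\Delta$ is a Laurent monomial in $\xi,\eta$ times a holomorphic
unit.

On $(0,\kappa^E]$ put $w=\kappa^E\xi$ and $\eta=\kappa$. The first formula,
with $e=E$, gives the same conclusion near the segment $[0,1]\times\{0\}$.

{\em Step 3: removing the ramification.}
This is the argument of the Abhyankar--Jung theorem. In a small polydisc
about a point of $\mathsf X$, or of the segment, the roots of $\Phi$ form an
unramified $\nu$-sheeted covering of the complement of $\{\xi\eta=0\}$.
Replace $(\xi,\eta,\kappa)$ by $(\xi^M,\eta^M,\sigma^M)$ with $M=\nu!$. The
covering becomes trivial.

The coefficients of $\Phi$ have poles only along the axes, and its leading
coefficient is a monomial times a unit. So each root is meromorphic, with
poles along the axes of order at most an integer $b$ that can be read off
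from $\Phi$. Being continuous, $G$ agrees with one root near each of the
points considered. Thus $(\xi\eta)^bG$ extends holomorphically to a
neighborhood of $\mathsf X$, respectively of the segment.

{\em Step 4: integration.}
Since $dw=Mw\,d\xi/\xi$, the integral over $[\kappa^{e+1},\kappa^e]$ is
$\sigma^{-b}$ times the left side of \eqref{eq:neck}, with
$h=Mw(\xi\eta)^bG$.

The integral over $(0,\kappa^E]$ is
$\sigma^{-b}\int_0^1\xi^{-b}h_1(\xi,\sigma)\,d\xi$, with $h_1$ holomorphic
near $[0,1]\times\{0\}$. It converges absolutely for all small $\sigma>0$, so
$h=\xi^{-b}h_1$ is holomorphic too. The integral therefore equals
$\sigma^{-b}\sum_j\sigma^j\int_0^1[\eta^j]h\,d\xi$.

In both cases $h$ is an explicitly known semialgebraic function on the real
region where $G$ is defined. The functions $[\eta^j]h$ and $[\xi^j]h$ that
occur, and the numbers $h_{jj}$, are limits of its derivatives, so they are
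semialgebraic and computable. Summing the finitely many contributions, with a
common denominator $N$ for the exponents, completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{th:ray}}\label{sec:ray}

Let $d=3$, with coordinates $(x,y,t)$. Absorb $\zz^{-\sv}$ into $F$, and let
$f$ be as in \eqref{eq:f}.

\begin{pr}\label{pr:loop}
One can compute a finite set $\Sigma'\subset\Qb$ with the following property.
Let $t:(0,1]\to\C\setminus\Sigma'$ be a continuous semialgebraic path with
$|t(1)|=1$. Then one can compute a function $g$ as in
Proposition~\ref{pr:expand} such that the continuation of $f$ along the path,
starting from $t(1)$, satisfies
\[
2\pi i\,f(t(\tau))=\int_0^1g(u,\tau)\,du.
\]
\end{pr}

\begin{proof}
The function
\[
A(x,t)=\frac1{2\pi i}\oint_{|y|=1}F(x,y,t)\,\frac{dy}{xy}
\]
is holomorphic on a computable product of annuli around $|x|=|t|=1$. It is
the sum of the residues of the integrand in $|y|<1$. Hence it is an explicit
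semialgebraic function, and it is algebraic over $\Qb(x,t)$. By exhaustion,
find an irreducible polynomial with $\Phi(x,t,A)=0$.

Let $\Delta(x,t)$ be the product of the leading coefficient and the
discriminant of $\Phi$ in its last variable. Compute $\Sigma'$ so that, for
$t\notin\Sigma'$, the polynomial $\Delta(\cdot,t)$ is nonzero and has
constant degree and a constant number of distinct roots. Over
$\C\setminus\Sigma'$, the set $\{\Delta\ne0\}$ is then a locally trivial
family of punctured planes. The set $\{\Delta\ne0,\ \Phi=0\}$ is a finite
covering of it.

Choose a rational polygon in the $x$-annulus that winds once around $0$ and
avoids the roots of $\Delta(\cdot,t(1))$. The graph of $A$ over it is a loop
in the covering. We claim that there is a continuous semialgebraic map
$(x,Y):[0,1]\times(0,1]\to\C^2$ which is this loop at $\tau=1$, is a closed
loop for each $\tau$, and satisfies
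\[
\Delta(x(u,\tau),t(\tau))\ne0,\qquad\Phi(x(u,\tau),t(\tau),Y(u,\tau))=0.
\]

By Hardt's theorem, the family of punctured planes is semialgebraically
trivial over some interval $0<\tau\le\tau_0$. Over $[\tau_0,1]$, local
triviality gives a continuous family of loops $x(\cdot,\tau)$. By compactness
we may replace it with a piecewise affine family having the same initial
polygon. Extend this to $(0,\tau_0]$ by the trivialization, and lift it to
the covering. The lift is semialgebraic, because its graph is a connected
component of a semialgebraic set. This proves the claim. Its conditions are
first-order, so such a map can be found by exhaustion.

For fixed $\tau$ and $t$ near $t(\tau)$, keep the loop $x(\cdot,\tau)$ and
let the simple root $Y$ vary with $t$. Then $\oint Y\,dx$ is a holomorphic
germ in $t$. By Cauchy's theorem the germs for nearby $\tau$ agree, and the
germ for $\tau=1$ is $2\pi if$. So we may take $g=Y\,\partial x/\partial u$,
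with value $0$ where the derivative does not exist. This is integrable in
$u$, since $Y(\cdot,\tau)$ is bounded and the real and imaginary parts of
$x(\cdot,\tau)$ are continuous and piecewise monotone.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ray}]
Enlarge $\Sigma$ to contain $\Sigma'$. Suppose that we have reached a circle
$|t|=R$, knowing that $R(f)\ge R$. For each $\rho\in\Sigma$ on it, choose a
semialgebraic path in $\{1\le|t|<R\}\setminus\Sigma$ with $|t(1)|=1$ and with
$t(\tau)=\rho(1-\tau)$ for small $\tau$. Propositions~\ref{pr:loop}
and~\ref{pr:expand} give the expansion \eqref{eq:series} of $2\pi if$ at
$\rho$.

The point $\rho$ is removable exactly when no term is singular. By
Lemma~\ref{lem:finite}, only finitely many coefficients need to be examined,
and Theorem~\ref{th:SOW} decides which of them vanish. If all points on the
circle are removable, pass to the next circle. If none is left, the sequence
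is eventually zero.

Otherwise $R(f)=R$, and we know the first singular term at each nonremovable
point of the circle. The local series converge, so they continue $f$ to slit
discs. Thus $f$ extends to a larger annulus, slit radially outward from these
points. The negative powers in \eqref{eq:f} sum to a function holomorphic on
$|t|\ge1$ and do not affect the singular terms. We may therefore apply the
transfer theorem \cite[Theorem~VI.5]{FS}. A first singular term
$(c+c'\log\tau)\tau^\alpha$ at $\rho$ contributes to $2\pi i\,a_{n\rr+\sv}$
an amount asymptotic to
\[
\rho^{-n}n^{-\alpha-1}\times
\begin{cases}
c/\Gamma(-\alpha)&\text{if }c'=0,\\
-c'\log n/\Gamma(-\alpha)&\text{if }c'\ne0,\ \alpha\notin\Z_{\ge0},\\
(-1)^{\alpha+1}\alpha!\,c'&\text{if }c'\ne0,\ \alpha\in\Z_{\ge0}.
\end{cases}
\]
Keep the contributions of largest order and put $\beta=-\alpha-1$. In the
first two cases $\Gamma(-\alpha)$ is a nonzero rational multiple of
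$\Gamma(\beta_0)$. In the third, $\Gamma(\beta_0)=1$. This gives
\eqref{eq:ray}.
\end{proof}

\section{From finitely many rays to a cone}\label{sec:cone}

In this section $d$ and $F$ are arbitrary. The existence of a finite system
of recurrences for the array $a_\mm$ is standard. We need a system that
satisfies a degree bound. A related comparison of contiguity relations with
critical points appears in \cite{MT}.

\begin{pr}\label{pr:rec}
One can compute a finite set $S\subset\Z^d$ containing $0$, a polynomial
$D\ne0$, and polynomials $D_{\sv,\ev,\sv'}$ of degree at most $\deg D$, such
that
\begin{equation}\label{eq:rec}
D(\mm)\,a_{\mm+\sv+\ev}=\sum_{\sv'\in S}D_{\sv,\ev,\sv'}(\mm)\,a_{\mm+\sv'}
\end{equation}
for all $\mm\in\Z^d$, all $\sv\in S$, and all $\ev\in\Z^d$ with $|\ev|=1$.
\end{pr}

\begin{proof}
Let $\theta_i=z_i\partial/\partial z_i$. Let $\D$ be the ring of differential
operators on the torus, generated over $\Qb$ by the $z_i^{\pm1}$ and the
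$\theta_i$. Put $F_\sv=\zz^{-\sv}F$. The coefficient of $\zz^\mm$ in
$p(\theta)F_\sv$ is $p(\mm)a_{\mm+\sv}$, so \eqref{eq:rec} is equivalent to a
finite list of identities between rational functions. These can be checked,
and it suffices to prove existence.

The module $M=\D F$ is a submodule of $\Qb[\zz^{\pm1},Q^{-1}]$, and so is
regular holonomic. Filter it by $M_j=\sum_\sv\Qb[\theta]_{\le j}F_\sv$. This
is the good filtration defined by the order of operators. Let $\chi$ be the
Euler characteristic of the de Rham complex of $M$, placed in degrees
$-d,\dots,0$. By regularity, the algebraic and analytic complexes give the
same value. We use two index formulae:
\begin{equation}\label{eq:index}
\dim_{\Qb(\theta)}\Qb(\theta)\otimes_{\Qb[\theta]}M\;=\;\chi\;=\;
\dim_{\Qb(\theta)}\Qb(\theta)\otimes_{\Qb[\theta]}\gr M.
\end{equation}
The first is the theorem of Loeser and Sabbah \cite{LS}; see also
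\cite{BBKP}. For the second, write the characteristic cycle of $M$, which is
also that of its de Rham complex, as $\sum n_iZ_i$. Franecki and Kapranov
\cite[Theorem~1.3]{FK} prove that $\chi=\sum n_i\deg(\theta|_{Z_i})$, where
the degree counts the points in a generic fiber of $\theta:Z_i\to\C^d$. This
sum is the generic rank of $\gr M$ over $\Qb[\theta]$.

The classes of the $F_\sv$ generate $\gr M$ over $\Qb[\theta]$. Choose $S_0$
of size $\chi$ so that the classes with $\sv\in S_0$ are independent. By
taking leading forms, we see that the $F_\sv$ with $\sv\in S_0$ are
independent in $M$. By \eqref{eq:index} they form a basis of
$\Qb(\theta)\otimes M$. Every $F_{\bf u}$ therefore satisfies a relation
\[
D(\theta)F_{\bf u}=\sum_{\sv'\in S_0}D_{\sv'}(\theta)F_{\sv'},\qquad D\ne0.
\]
If $j=\max\deg D_{\sv'}$ exceeded $\deg D$, the image of this relation in
$M_j/M_{j-1}$ would contradict the choice of $S_0$. Finally take
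$S=S_0\cup\{0\}$, and multiply the finitely many relations needed by suitable
polynomials so that they share one $D$.
\end{proof}

Let $D_0$ be the leading homogeneous part of $D$, and put
$\|a\|_\mm=\max_{\sv\in S}|a_{\mm+\sv}|$.

\begin{cor}\label{cor:lip}
Let $\rr$ be primitive with $D_0(\rr)\ne0$. There are $\ee>0$ and $C>1$ such
that, for all large $n$ and $|\mm-n\rr|\le\ee n$,
\[
C^{-|\mm-n\rr|}\,\|a\|_{n\rr}\le\|a\|_\mm\le C^{|\mm-n\rr|}\,\|a\|_{n\rr}.
\]
Consequently
\begin{equation}\label{eq:min}
1/\Lambda_F(\rr)=\min_{\sv\in S}R(f_\sv)=\min_{\sv\in\Z^d}R(f_\sv).
\end{equation}
\end{cor}

\begin{proof}
For small $\ee$ and large $n$, the value $|D(\mm)|$ is at least a positive
constant times $n^{\deg D}$ on the indicated ball. So the ratios
$D_{\sv,\ev,\sv'}/D$ are uniformly bounded there. By \eqref{eq:rec}, a unit
step within the ball multiplies $\|a\|_\mm$ by at most a constant $C$. Join
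$n\rr$ and $\mm$ by a shortest lattice path, and traverse it in both
directions. Taking $n$th roots gives \eqref{eq:min}.
\end{proof}

\section{Homology near a removable point}\label{sec:hodge}

Now let $F=Q^{-k}$. Put $U=(\C^*)^d\setminus\sing$, and let $U_t$ denote a
fiber of the coordinate $t$. By resolution of singularities, compute a smooth
projective compactification of $U$, with simple normal crossing boundary, on
which $t$ extends to a morphism to $\mathbb P^1$. Enlarge $\Sigma$ to contain
the finite critical values of $t$ on this variety and on all intersections of
boundary components.

Over $B=\C\setminus\Sigma$ the family $U_t$ is locally trivial. The groups
$H^{d-1}_c(U_t,\Q)$ form an admissible, graded-polarizable variation of mixed
Hodge structure $\mathcal H$ on $B$. For this and the other facts from Hodge
theory used below, see \cite{SZ,Sai,PS}. We write $\HW$ and $\HF$ for the
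weight and Hodge filtrations.

Fix $\rho\in\Sigma$ with $|\rho|>1$. Choose a small circle $\mathcal C$ about
$\rho$ whose closed disc contains no other point of $\Sigma$, and an
algebraic point $t_1\in\mathcal C$ with $1<|t_1|<|\rho|$. Transport the torus
in \eqref{eq:f} from a point of the unit circle to $t_1$, along a path in
$B\cap\{1\le|t|<|\rho|\}$. This gives a class
$\gamma\in H_{d-1}(U_{t_1},\Q)$.

\begin{defn}
Let $\mu$ be the monodromy along $\mathcal C$, and put
$\delta=\mu\gamma-\gamma$. If the orbit of $\gamma$ under $\mu$ is finite,
let $\Theta\in H_d(U,\Q)$ be the class swept out by the average of the orbit
as $t$ goes once around $\mathcal C$.
\end{defn}

Since $H_d(U_{t_1})=0$, the Wang sequence shows that $\Theta$ is well
defined. We can compute $\gamma$, $\mu$, $\delta$ and $\Theta$ by
triangulating the parts of $U$ over the path and over $\mathcal C$.
Finiteness of the orbit is read off from the minimal polynomial of $\mu$ on
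its span.

For a smooth variety $Y$ of dimension $n$, we identify $H_n(Y,\Q)$ with
$H^n_c(Y,\Q)$ by Poincar\'e duality.

\begin{lem}\label{lem:pole}
Let $Y\subset(\C^*)^n$ be the complement of the zero set of a nonzero Laurent
polynomial $q$. If $\psi\in H_n(Y,\Q)$ annihilates
$\xx^{-\sv}q^{-k}\,d\xx/\xx$ for every $\sv\in\Z^n$, then
$\psi\in\HF^kH^n_c(Y)$.
\end{lem}

\begin{proof}
The variety $Y$ is the complement of a hypersurface in $\mathbb P^n$. By the
theorem of Deligne and Dimca \cite{DD}, each class in $\HF^{n-k+1}H^n(Y)$ is
represented by a rational $n$-form with poles of order at most $k$ along that
hypersurface. Such a form is a linear combination of the given forms. The
annihilator of $\HF^{n-k+1}H^n(Y)$ is $\HF^kH^n_c(Y)$.
\end{proof}

We also use the elementary fact that
\begin{equation}\label{eq:zero}
\text{a rational class in }\HF^k\cap\HW_{2k-1}\text{ is zero.}
\end{equation}
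Indeed, $\HF^k\cap\overline{\HF^k}=0$ in each graded piece of weight less
than $2k$.

The idea of testing a cycle against all forms of bounded pole order comes
from the lacuna theory of Atiyah, Bott and G\aa rding \cite{ABG}. The next
proposition applies it with no assumption on the fiber over $\rho$ or on its
behavior at infinity.

\begin{pr}\label{pr:hodge}
Let $d\le2k+2$, and suppose that $R(f_\sv)>|\rho|$ for every $\sv\in\Z^d$.
Then the orbit of $\gamma$ is finite, and
\[
\delta\in(\HF^k\cap\HW_{d-2})H^{d-1}_c(U_{t_1}),\qquad
\Theta\in(\HF^k\cap\HW_{d-2})H^d_c(U).
\]
\end{pr}

\begin{proof}
Each $f_\sv$ continues along all paths in $B$ and is holomorphic at $\rho$.
It is therefore holomorphic on the closed disc bounded by $\mathcal C$. In
particular, all the classes $\mu^j\gamma$ give the same integral of
$\zz^{-\sv}F\,d\xx/\xx$. Let $E$ be the rational span of the classes
$\mu^j\delta$, $j\in\Z$. Lemma~\ref{lem:pole} gives $E\subset\HF^k$.

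With $\sing_t$ denoting a fiber of $\sing$, the exact sequence
\[
H^{d-2}_c(\sing_t)\longrightarrow H^{d-1}_c(U_t)\longrightarrow
H^{d-1}_c((\C^*)^{d-1})=\Q(0)
\]
shows that $\mathcal H$ has weights at most $d-2\le2k$. This proves the
assertion about $\delta$.

By \eqref{eq:zero}, $E$ embeds in $\gr^\HW_{2k}$, and its image consists of
Hodge classes. The $\mu$-invariant polarization $\langle\ ,\ \rangle$ of this
graded piece is therefore definite on $E$. As $\mu$ also preserves a lattice
in $E$, some power $\mu^m$ with $m\ge1$ is the identity on $E$. The class
$\psi=\mu^m\gamma-\gamma$ lies in $E$, and in $\gr^\HW_{2k}$ we have
\[
\langle\psi,\psi\rangle=\langle\mu^m\gamma,\psi\rangle-\langle\gamma,\psi\rangle
=\langle\gamma,\mu^{-m}\psi\rangle-\langle\gamma,\psi\rangle=0.
\]
Hence $\psi=0$, and the orbit is finite.

Cauchy's theorem now gives, for every $\sv$,
\[
\int_\Theta\zz^{-\sv}F\,\frac{d\xx}\xx\wedge dt
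=\pm(2\pi i)^{d-1}\oint_{\mathcal C}f_\sv(t)\,dt=0.
\]
So $\Theta\in\HF^k$ by Lemma~\ref{lem:pole}.

It remains to bound the weight of $\Theta$. Give the space $\mathcal H^\mu$
of local invariants its limit mixed Hodge structure at $\rho$. For a
polarized variation of weight $j$, the local invariants lie in the kernel of
the logarithm of the unipotent part of the monodromy, and so have limit
weights at most $j$. Applying this to the graded pieces of $\mathcal H$ shows
that $\mathcal H^\mu$ has weights at most $d-2$. Up to sign, sweeping around
$\mathcal C$ is the composite
\[
\mathcal H^\mu\longrightarrow H^1_c(B,\mathcal H)\longrightarrow
H^d_c(U\cap t^{-1}B)\longrightarrow H^d_c(U).
\]
The first arrow is the connecting map at the puncture. The second is the
Leray edge map, which exists because the fibers are smooth and affine, so
that $H^j_c(U_t)=0$ for $j<d-1$. The third is extension by zero. All three
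are morphisms of mixed Hodge structures \cite{Sai}. Thus
$\Theta\in\HW_{d-2}$.
\end{proof}

For $d\le2k+1$ both classes vanish, by \eqref{eq:zero}. For $d=2k+2$, the
first dimension covered by the lacuna theorem of \cite{BMP}, they are Hodge
classes. When $k=1$ this is enough to certify the vanishing of their periods.

\begin{lem}\label{lem:lef}
Let $Y$ be a smooth affine variety of dimension $n$ over $\Qb$, and let
$\psi\in H_n(Y,\Q)$ lie in $(\HF^1\cap\HW_2)H^n_c(Y)$. If
$\omega\in H^n_{\rm dR}(Y)$ and $\int_\psi\omega=0$, then this period is
formally zero.
\end{lem}

\begin{proof}
Take a smooth projective compactification $X$ of $Y$ with simple normal
crossing boundary $Z$. Then $H^n_c(Y)=H^n(X,Z)$ is an effective Nori motive.
Its weight filtration is motivic, and $\gr^\HW_j$ is a subquotient of
$H^j(Z_j)$, where $Z_j$ is the disjoint union of the closed strata of
dimension $j$ \cite[Chapters~9 and~10]{HMS}. Hence $\gr^\HW_0$ and
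$\gr^\HW_1$ belong to $\mathcal M_1$.

Polarizable Hodge structures are semisimple, so the Hodge classes in
$\gr^\HW_2$ lift to Hodge classes in $H^2(Z_2)$. By the Lefschetz theorem on
$(1,1)$-classes, these are rational combinations of classes of divisors,
which may be taken over $\Qb$. The Hodge classes thus form a submotive of
$\gr^\HW_2$ that is a sum of copies of $\Q(-1)=H^1(\mathbb G_m)$. Let $M$ be
its preimage in $\HW_2$. Then $\psi\in M$, and $M\in\mathcal M_1$ because
$\mathcal M_1$ is closed under extensions.

Poincar\'e duality is an isomorphism of Nori motives
$H^n(Y)\cong H^n_c(Y)^\vee(-n)$. So $\psi$, as a functional on $H^n(Y)$,
factors through the quotient $M^\vee(-n)=M'(1-n)$, where
$M'=M^\vee(-1)\in\mathcal M_1$. By functoriality, the symbol of
$\int_\psi\omega$ is the symbol of $(2\pi i)^{n-1}$ times that of a period of
$M'$. The latter period vanishes, and Theorem~\ref{th:HW} applies.
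\end{proof}

\section{Proof of Theorem~\ref{th:cone}}\label{sec:proof}

In case (i), compute $S$ and $D_0$ by Proposition~\ref{pr:rec}. Apply
Theorem~\ref{th:ray} for each $\sv\in S$, and use \eqref{eq:min}.

In case (ii) we first reduce to $P=1$. Where $P\ne0$, the functions $F$ and
$Q^{-k}$ generate the same $\D$-module. So the quotient $\D Q^{-k}/\D F$ is
supported in $\{P=0\}$. It is also a subquotient of $\Qb[\zz^{\pm1},Q^{-1}]$.
Its characteristic variety is therefore a union of conormal varieties of
strata, where $U$ counts as a stratum, and its support is a union of closures
of strata. By the hypothesis on $P$, and leaving aside the trivial case
$P=0$, the quotient is zero. Each of the two coefficient arrays is thus a
finite combination of shifts of the other, with polynomial coefficients.
Hence $\Lambda_F=\Lambda_{Q^{-k}}$.

Now let $F=Q^{-k}$, and compute $S$ and $D_0$. Let $\Sigma$ be as in
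Section~\ref{sec:hodge}, large enough to contain the singular points of
annihilating operators $L_\sv$ for all $\sv\in S$. By \eqref{eq:min}, we must
find $R_*=\min_{\sv\in S}R(f_\sv)$. Suppose that we have reached a circle
$|t|=R$, knowing that $R_*\ge R$. We decide whether $R_*=R$ as follows.

For each $\rho\in\Sigma$ on the circle, compute $\gamma$ and $\mu$. If some
orbit is infinite, then $R_*=R$ by Proposition~\ref{pr:hodge} and
\eqref{eq:min}. Otherwise form, for each such $\rho$ and each $\sv\in S$, the
periods
\begin{align}
&\int_\delta\partial_t^j(\zz^{-\sv}F)\big|_{t=t_1}\,\frac{d\xx}\xx
&&(0\le j<\operatorname{ord}L_\sv),\label{eq:list1}\\
&\int_\Theta(t-\rho)^j\,\zz^{-\sv}F\,\frac{d\xx}\xx\wedge dt
&&(0\le j<K),\label{eq:list2}
\end{align}
where $K$ is given by Lemma~\ref{lem:finite} for $L_\sv$ and $\rho$.

Up to a nonzero factor, the numbers \eqref{eq:list1} are the initial values,
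at the ordinary point $t_1$, of the difference between $f_\sv$ and its
continuation around $\mathcal C$. They vanish exactly when $f_\sv$ is
single-valued near $\rho$. In that case, polynomial growth and
Lemma~\ref{lem:finite} show that $f_\sv$ has a pole of order at most $K$ at
$\rho$. The numbers \eqref{eq:list2} are then nonzero multiples of the
coefficients of its principal part. Thus $R_*>R$ if and only if every period
in this finite list is zero.

Run two procedures in parallel, in the manner of the algorithms for Hodge
classes in \cite{Sim}. The first approximates the periods with increasing
rigorous precision, and stops if it finds one that is nonzero. This is
possible because $U$ and $U_{t_1}$ are open in affine space, so the classes
have piecewise affine representatives with rational vertices. The second
lists the consequences of the formal relations, and stops when all the
periods have been shown to be formally zero. Whichever stops gives the
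correct answer.

If $R_*=R$, the first procedure stops. Suppose that $R_*>R$. By
\eqref{eq:min}, $R(f_\sv)>R$ for {\em every} $\sv\in\Z^d$, so
Proposition~\ref{pr:hodge} applies at each $\rho$ on the circle. If
$d\le2k+1$, then $\delta$ and $\Theta$ are zero, and so their periods are
formally zero. The only remaining case is $d=4$ and $k=1$. Then
Lemma~\ref{lem:lef}, applied to $(U_{t_1},\delta)$ and to $(U,\Theta)$, shows
that all periods in the list are formally zero. In both cases the second
procedure stops.

After finitely many circles we have found $R_*$, or have shown that it is
infinite. Then $\Lambda_F(\rr)=1/R_*$, with $1/\infty=0$. \qed

\section{Application: which constants occur}\label{sec:const}

\begin{proof}[Proof of Theorem~\ref{th:const}]
Suppose that $a_{n\rr+\sv}\to c\ne0$. The sum
$u_n=\sum_jp_j(R/\rho_j)^n$ from \eqref{eq:ray} is bounded. It does not tend
to zero, since its mean square is $\sum|p_j|^2$. This forces $R=1$ and
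$\beta=e=0$. Taking Ces\`aro means, we find that some $\rho_j$ equals $1$ and
that $c=p_j/\pi$.

Conversely, let $\varphi$ be semialgebraic and analytic on $[a,b]$, and put
$\Psi(w,v)=\varphi(w)\sqrt{1-v}$. Near any point $(w_0,0)$ with
$w_0\in[a,b]$, we can write $\Psi=H(w,v,y(w,v))$. Here $y$ is a simple root
of a polynomial $E(w,v,y)$, the rational function $H$ is regular at the
point, and both are defined over $\Qb$. For algebraic $w_0$ this is the
standard \'etale presentation of an algebraic germ \cite{DL}. For
transcendental $w_0$ one may take $y=\Psi$.

Following Furstenberg \cite{Fur}, write $\Psi$ as the residue of $HE_y/E$
inside a small circle. After an affine change of $y$, we obtain a rational
function $G(w,v,y)$ over $\Qb$ whose constant term on $|y|=1$ is $\Psi(w,v)$,
for all $(w,v)$ near $(w_0,0)$.

By compactness, $[a,b]$ splits into finitely many intervals
$[w_1-\ell,w_1+\ell]$ with algebraic endpoints, each served by one such $G$
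for small $v$. These data can be found by exhaustion. For one interval, put
$X=(x+x^{-1})/2$ and
\[
F(x,y,t)=\frac{\ell\;G(w_1+\ell X,\ tX^2,\ y)}{1-t},
\]
expanded on $|x|=|y|=1$ with $|t|$ small. The coefficients of $x^0y^0t^n$ are
the partial sums of the Taylor coefficients of
\[
\frac\ell{2\pi}\int_0^{2\pi}\varphi(w_1+\ell\cos\vartheta)\,
\sqrt{1-t\cos^2\vartheta}\;d\vartheta.
\]
This Taylor series converges absolutely at $t=1$, where the square root is
$|\sin\vartheta|$. The partial sums therefore tend to
$\pi^{-1}\int_{w_1-\ell}^{w_1+\ell}\varphi(w)\,dw$. Adding the functions $F$
over all intervals, and over all the integrals making up $p$, completes the
proof.
\end{proof}

\section{Concluding remarks}

\subsection*{More variables}

The connection problem in arbitrary dimension is not solved here. In four
variables we obtain the exponential rate but not the full leading term, and
we exclude special numerators and special directions. The latter restrictions
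are what allow Proposition~\ref{pr:hodge} to be used. Without them, a factor
$1/(1-t)$ as in Example~\ref{eg:landen} makes the rate depend on the
vanishing of a single period of a surface.

For $1/Q$ in five variables, the same reasoning leads to rational classes in
$\HF^1\cap\HW_3$. The role of the Lefschetz theorem would then fall to a case
of the generalized Hodge conjecture for threefolds.

\begin{problem}
Is $\Lambda_{1/Q}(\rr)$ computable in generic directions when $d=5$?
\end{problem}

\subsection*{Practical algorithms}

Our use of exhaustion gives no bound on the running time. In practice,
numerical continuation disposes of every nonzero connection coefficient, and
the exact test is needed only for the few that appear to vanish. The loops in
Proposition~\ref{pr:loop} could be obtained by tracking roots, and the test
of \cite{SOW} works with divisor arithmetic on curves.

\begin{problem}
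Bound the complexity of Theorem~\ref{th:ray} in terms of the degree and
height of $F$, and implement the algorithm.
\end{problem}

\end{document}
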